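\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\expit}{\operatorname{expit}}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}

\title{The Efficiency Bound for Causal Effects in Sparse Models\\ and Its Attainment by Covariate Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
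We study how precisely a mean potential outcome can be estimated from $n$ observations on $d$ covariates when the outcome model is linear with $s_2$ nonzero coefficients and the propensity score model is sparse and logistic. The covariate balancing estimator of Ning, Peng and Imai has asymptotic variance $V$, the efficiency bound of the nonparametric model. We determine the efficiency bound of the sparse model itself, for sub-Gaussian designs with bounded spectrum. When $s_2=o(\sqrt n/\log(d\vee n))$, the bound is the variance of the best weights that balance each covariate to within $o(1/s_2)$. It can be smaller than $V$ by an arbitrarily large factor, and it can exceed the Cram\'er--Rao bound of every submodel with a fixed support. We propose a balancing estimator with two levels of tolerance that needs no propensity score model, comes with honest confidence intervals, and attains the bound when its working variance function is correct. We then show that, for $d\ge n^{1+c}$ and a nondegenerate design, the bound jumps to $V$ as soon as $s_2$ is of order $\sqrt n/\log d$. An example with closed-form variances illustrates both results.
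\end{abstract}

\section{Introduction}

Observational studies often record more potential confounders than units. A common response is to fit a sparse logistic model for the propensity score and a sparse linear model for the outcome, with $s_1$ and $s_2$ nonzero coefficients. \citet{npi} combine the two fits through covariate balancing. Their Theorem~1 states that, if $(s_1\vee s_2)\log(d\vee n)=o(\sqrt n)$, the resulting estimator of $\mu=\E\{Y(1)\}$ is asymptotically normal with variance
\begin{equation}\label{eq:V}
V=\Var\big[\E\{Y(1)\mid X\}\big]+\E\{\sigma^2(X)/\pi(X)\},
\end{equation}
where $\pi$ is the propensity score and $\sigma^2(X)=\Var\{Y(1)\mid X\}$. This is the bound of \citet{hahn} for the model with an unrestricted outcome regression. It is not a lower bound for the sparse model in which the theorem is proved.

In this paper, we replace $V$ by the smallest possible variance. Let $V(\tau)$ be the variance obtained from the best population weights that balance every covariate to within $\tau$; see \eqref{eq:Vtau}. We show that the efficiency bound for regular estimators is
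\[
\begin{cases}
V_*=\displaystyle\lim_{M\to\infty}\lim_{n\to\infty}V\{1/(Ms_2)\},& s_2\log(d\vee n)=o(\sqrt n),\\[6pt]
V,& s_2\log d\gtrsim\sqrt n .
\end{cases}
\]
The second case requires $d\ge n^{1+c}$ and a mild nondegeneracy condition. We have $V_*<V$ unless $\sigma^2/\pi$ is asymptotically linear in the covariates. Hence $V$ can generally be improved throughout the sparsity range of \citet{npi}, and it becomes optimal exactly where that range ends. We construct an estimator that attains $V_*$, and we also give local minimax bounds that cover irregular estimators.

These results connect three lines of research. We summarize them here and give details in Section~\ref{sec:compare}.

First, many authors attain $V$ in high dimensions \citep{farrell,dml,tan,bwz,ws}. Much of the recent progress concerns the sparsity needed for root-$n$ inference \citep{bcnz,lww}. \citet{lww} require only one of the two models to be sparse. They leave efficiency open, pointing out that it calls for lower bounds with sharp constants. We supply such bounds.

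Second, minimum-variance balancing weights \citep{zub,aiw,hw} can exploit a linear outcome model, and their variance can fall below $V$. In sparse models they are used with one tolerance for all covariates. We show that no single tolerance justified by the usual bias bound is efficient in general. Our method keeps the idea of \citet{npi} that a subset of covariates, chosen with the help of the outcome, should be balanced more tightly than the rest.

Finally, \citet{jvdg} and \citet{vdg} study efficiency in sparse regression through parametric submodels and obtain matching bounds in special cases. We show that submodels with a fixed support do not determine the bound. Mixtures of sparse alternatives imitate dense perturbations of the regression, and beyond the threshold $\sqrt n/\log d$ they imitate nonlinear ones.

We use the following notation. Let $\ell=\log(d\vee n)$ and $\expit(x)=1/(1+e^{-x})$. For a vector $v$, $\|v\|_q$ is the $\ell_q$ norm, $\|v\|_0$ is the number of nonzero entries, and $v_S$ is $v$ with the entries outside $S$ set to zero. The sub-Gaussian norm is $\|G\|_{\psi_2}=\sup_{p\ge1}p^{-1/2}(\E|G|^p)^{1/p}$. We write $\PP_I$ for the average over $i\in I$, and $c,C$ for positive constants that do not depend on $n$. The distribution of the data, $d$, $s_1$ and $s_2$ may all change with $n$.

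\section{The Proposed Methodology}

\subsection{Setup}

We observe $n$ independent copies of $O=(X,T,Y)$, where $X\in\RR^d$, the treatment $T$ is binary, and $Y=Y(T)$. As in \citet{npi}, the target is $\mu=\E\{Y(1)\}$; the control mean is handled by exchanging the two arms. The outcome model is
\[
Y(1)=\alpha^\top X+\epsilon,\qquad \E(\epsilon\mid X)=0 .
\]
Write $\xi=\E X$ and $g=\alpha^\top X-\mu$. The function $\varphi=g+T\epsilon/\pi(X)$ has variance $V$.

For a tolerance $\tau\ge0$, define
\begin{equation}\label{eq:Vtau}
V(\tau)=\E g^2+\min_{w}\Big\{\E(\pi\sigma^2w^2):\ \|\E\{(\pi w-1)X\}\|_\infty\le\tau\Big\},
\end{equation}
where $w$ ranges over functions of $X$. The choice $w=1/\pi$ is feasible, so $V(\tau)\le V(0)\le V$.

The minimizer has a Lasso form. For a working variance function $\omega(x)$, bounded above and away from zero, put $J=\E(TXX^\top/\omega)$ and
\begin{equation}\label{eq:theta}
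\theta_\tau=\argmin_\theta\Big\{\tfrac12\theta^\top J\theta-\xi^\top\theta+\tau\|\theta\|_1\Big\},\qquad w_\tau=\theta_\tau^\top X/\omega(X).
\end{equation}
If $\omega$ is proportional to $\sigma^2$, then $w_\tau$ solves \eqref{eq:Vtau}. For $\omega=\sigma^2$, Lemma~\ref{lem:pop} also gives
\begin{equation}\label{eq:gap}
V-V(0)=\E\{\pi\sigma^2(1/\pi-w_0)^2\},\qquad 0\le V(0)-V(\tau)\le2\tau\|\theta_0\|_1 .
\end{equation}

\subsection{Covariate Balancing with Two Tolerances}\label{sec:method}

Let $\lambda=A\sqrt{\ell/n}$ for a large constant $A$. Choose a loose tolerance $\tau\ge\lambda$ and a threshold $t$. Split the sample into two halves $I'$ and $I$. If one of the programs below is infeasible, set its solution to zero.

\begin{description}
\item[Step 1:] On $I'$, compute the Lasso estimator
\[
\hat\alpha\in\argmin_a\ \tfrac12\PP_{I'}T(Y-a^\top X)^2+\lambda\|a\|_1
\]
and a working variance function $\hat\omega$. The default is $\hat\omega\equiv1$.

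\item[Step 2:] For each $j$, let $\gamma^{(j)}\in\RR^{I'}$ minimize $\PP_{I'}T\gamma^2$ subject to $\|\PP_{I'}T\gamma X-e_j\|_\infty\le\lambda$, where $e_j$ is the $j$th unit vector. Set
\[
\check\alpha_j=\hat\alpha_j+\PP_{I'}T\gamma^{(j)}(Y-\hat\alpha^\top X),\qquad
\hat S=\{j:|\check\alpha_j|>t/\sqrt n\},\qquad \tilde\alpha=\hat\alpha_{\hat S}.
\]

\item[Step 3:] Let $\hat w\in\RR^I$ minimize $\PP_IT\hat\omega w^2$ subject to
\[
|\PP_I(Tw-1)X_j|\le\lambda\quad(j\in\hat S),\qquad |\PP_I(Tw-1)X_j|\le\tau\quad(j\notin\hat S).
\]

\item[Step 4:] Put $\hat\mu_I=\PP_I\{\tilde\alpha^\top X+T\hat w(Y-\tilde\alpha^\top X)\}$. Exchange the halves, and let $\hat\mu$ be the average of the two estimates, weighted by the sizes of the halves.
\end{description}

We estimate the variance by the sample average $\hat V$ of $\{\hat\alpha^\top X-\hat\mu+T\hat w(Y-\hat\alpha^\top X)\}^2$, where each unit uses the $\hat\alpha$ computed from the other half.

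Step 2 computes the debiased Lasso of \citet{jm}, but uses it only for screening. The threshold $t$ will diverge slowly and may be far below $\sqrt{\log d}$, so $\hat S$ may contain many irrelevant covariates. They carry a vanishing share of the imbalance, and balancing them tightly costs nothing asymptotically. In return, the coefficients outside $\hat S$ have $\ell_1$ norm of order $s_2t/\sqrt n$, whereas the Lasso error is of order $s_2\sqrt{\ell/n}$. This gain allows $\tau$ to approach $1/s_2$.

\section{Theoretical Properties}

\subsection{Assumptions}

Fix a constant $C_0$.

\begin{assumption}[Unconfoundedness]\label{a1}
$Y(1)$ is independent of $T$ given $X$.
\end{assumption}

\begin{assumption}[Overlap]\label{a2}
$1/C_0\le\pi(X)\le1-1/C_0$ almost surely.
\end{assumption}

\begin{assumption}[Design]\label{a3}
The first coordinate of $X$ equals one. For every unit vector $v$, $\|v^\top X\|_{\psi_2}\le C_0$ and $\E(v^\top X)^2\ge1/C_0$.
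\end{assumption}

Assumption \ref{a3} is of the kind used by \citet{bwz} and \citet{ws}. It is stronger than the conditions of \citet{npi}, who bound only the coordinatewise sub-Gaussian norms and the sparse eigenvalues.

\begin{assumption}[Outcome model]\label{a4}
The linear model holds with $\|\alpha\|_0\le s_2$ and $\|\alpha\|_2\le C_0$. Given $X$, the error has sub-Gaussian norm at most $C_0$ and variance $\sigma^2(X)\ge1/C_0$.
\end{assumption}

\begin{assumption}[Propensity score model]\label{a5}
$\pi(X)=\expit(\beta^\top X)$ with $\|\beta\|_0\le s_1$.
\end{assumption}

Here $s_1,s_2\ge1$. Let $\M$ be the set of laws of $O$ that satisfy Assumptions \ref{a1}--\ref{a5}. Assumption~\ref{a5} is used only to attain $V$. Our lower bounds leave $\pi$ unchanged, so they hold even if the propensity score is known.

\subsection{Asymptotic Distribution of the Proposed Estimator}

\begin{theorem}[Asymptotic Normality with Smaller Variance]\label{thm:upper}
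Suppose that Assumptions \ref{a1}--\ref{a4} hold, $s_2\ell=o(\sqrt n)$, the constant $A$ is large enough, and
\begin{equation}\label{eq:tuning}
t\to\infty,\qquad \tau/\lambda\to\infty,\qquad s_2\tau t\to0 .
\end{equation}
Suppose also that $\hat\omega$ and a nonrandom function $\omega$ take values in $[1/C,C]$, and that $\int(\hat\omega-\omega)^2dP=o_p(1)$ for both halves. Then
\[
\hat\mu-\mu=\frac1n\sum_{i=1}^n\varphi_\tau(O_i)+o_p(n^{-1/2}),\qquad \varphi_\tau=g+Tw_\tau(X)\epsilon .
\]
Moreover, $\hat V-\E\varphi_\tau^2=o_p(1)$ and $\sqrt n(\hat\mu-\mu)/\hat V^{1/2}\to_dN(0,1)$. If $\omega$ is proportional to $\sigma^2$, then $\E\varphi_\tau^2=V(\tau)\le V$.
\end{theorem}

The theorem holds along every sequence of laws that satisfies its conditions. The interval $\hat\mu\pm z_{1-\eta/2}(\hat V/n)^{1/2}$ is therefore honest, whether or not the working variance is correct. The choice $\tau=\ell^{3/4}/\sqrt n$ and $t=\ell^{1/4}$ satisfies \eqref{eq:tuning} over the whole range $s_2\ell=o(\sqrt n)$. A sharper bound on $s_2$ permits a larger $\tau$ and hence a smaller variance.

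\subsection{The Efficiency Bound When the Outcome Model Is Very Sparse}

We call a sequence $P_n$ \emph{interior} if it satisfies Assumptions \ref{a1}--\ref{a5} with $(s_2,C_0)$ replaced by $(s_2/2,C_0/2)$. In the rest of this section, $V$ and $V(\tau)$ are evaluated at $P_n$.

\begin{definition}[Regularity]
An estimator $\bar\mu$ is \emph{regular at $P_n$ with limit $Z$} if $\sqrt n\{\bar\mu-\mu(Q_n)\}\to_dZ$ under every sequence $Q_n\in\M$ with $\|Q_n-P_n\|_{TV}\to0$.
\end{definition}

This is the local form of the uniformity that underlies honest normal confidence intervals. To cover all other estimators, we say that \emph{the local minimax variance is at least $\bar V$} if
\[
\liminf_{n\to\infty}\ \sup_{Q\in\M:\ \|Q-P_n\|_{TV}\le n^{-1/5}}\E_Q\Lambda\big(\sqrt n\{\bar\mu-\mu(Q)\}\big)\ \ge\ \E\Lambda\{N(0,\bar V)\}
\]
for every estimator $\bar\mu$ and every bounded, continuous, even loss $\Lambda\ge0$ that is nondecreasing on $[0,\infty)$.

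We assume that $V$ and, for each positive integer $M$, $V\{1/(Ms_2)\}$ converge as $n\to\infty$. All these quantities are bounded, so this can always be arranged by passing to a subsequence. Define the increasing limit
\[
V_*=\lim_{M\to\infty}\lim_{n\to\infty}V\{1/(Ms_2)\}.
\]

\begin{theorem}[Efficiency Bound below the Threshold]\label{thm:low}
Let $P_n$ be interior, $s_2\ge4$ and $s_2\ell=o(\sqrt n)$.
\begin{itemize}
\item[(1)] The limit $Z$ of every estimator that is regular at $P_n$ satisfies $\Var(Z)\ge V_*$.
\item[(2)] Let $\hat\omega$ be a nonrandom function with values in $[1/C,C]$ that is proportional to the variance function of $P_n$. Take $\tau=1/(M_ns_2)$ and $t=M_n^{1/2}$, with $M_n\to\infty$ slowly enough. Then $\hat\mu$ is regular at $P_n$ with limit $N(0,V_*)$.
\item[(3)] If $\tau\le1/2$ and $s_2\tau\to\infty$, the local minimax variance is at least $\liminf_nV(\tau)$.
\end{itemize}
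\end{theorem}

Parts (1) and (2) identify the bound exactly. The critical tolerance is $1/s_2$, with no logarithmic factor. Under homoskedasticity, the default $\hat\omega\equiv1$ is efficient. Part (3) shows that $V_*$ is also the local minimax variance whenever $V(\tau)\to V_*$ for some $\tau$ with $s_2\tau\to\infty$. By \eqref{eq:gap}, this is the case when $s_2\to\infty$ and $\|\theta_0\|_1=o(s_2)$.

The lower bound rests on the following observation. The direction $\theta_\tau$ may be dense, so $\alpha+h\theta_\tau/\sqrt n$ need not belong to the model. If $\|\theta_\tau\|_1=O(s_2)$, however, it is the mean of a random sparse vector, and for small $h$ the data can barely tell the mixture from its mean.

\subsection{The Efficiency Bound When the Outcome Model Is Less Sparse}

We now require that the covariates do not almost all vanish on a subpopulation:
\begin{equation}\label{eq:nondeg}
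\lim_{\delta\downarrow0}\limsup_{n\to\infty}P_n(\|X\|_2^2\le\delta d)=0 .
\end{equation}
This holds, for instance, whenever $\|X\|_2^2/d$ concentrates around its mean.

\begin{theorem}[Efficiency Bound at and above the Threshold]\label{thm:high}
Let $P_n$ be interior and satisfy \eqref{eq:nondeg}. Suppose that $d/n\to\infty$ and $\log d=o(\sqrt n)$.
\begin{itemize}
\item[(1)] If $\liminf_n s_2\log(d/n)/\sqrt n>0$, the limit $Z$ of every estimator that is regular at $P_n$ satisfies $\Var(Z)\ge\lim_nV$.
\item[(2)] If $s_2\log(d/n)/\sqrt n\to\infty$, the local minimax variance is at least $\lim_nV$.
\end{itemize}
\end{theorem}

Every alternative used in the proof has an exactly linear, sparse regression. It places small coefficients on a random set of covariates, and it makes the same covariates slightly correlated with a nonlinear function of $X$. Neither change can be detected, but their product acts on the data like a nonlinear shift of the regression. At this level of sparsity, therefore, linearity carries no first-order information.

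The bound $V$ is attained by a variant of the debiased inverse probability weighting estimator of \citet{ws}. We record this for completeness and claim no novelty for the method.

\begin{proposition}[Attainment of $V$]\label{prop:V}
Suppose that Assumptions \ref{a1}--\ref{a5} hold, $s_1\ell=o(\sqrt n)$ and $s_2\ell=o(n)$. The estimator $\hat\mu^\dagger$ defined in Section~\ref{sec:proofV} satisfies $\hat\mu^\dagger-\mu=n^{-1}\sum_i\varphi(O_i)+o_p(n^{-1/2})$. It is regular at $P_n$ with limit $N(0,\lim_nV)$.
\end{proposition}

When $d\ge n^{1+c}$ we have $\log(d/n)\asymp\ell$, and the preceding results combine as follows.

\begin{corollary}[Dichotomy]
Let $P_n$ be interior and satisfy \eqref{eq:nondeg}. Suppose that $d\ge n^{1+c}$, $s_1\ell=o(\sqrt n)$ and $4\le s_2=o(n/\ell)$. The smallest asymptotic variance of a regular estimator is $V_*$ if $s_2\ell/\sqrt n\to0$, and it is $\lim_nV$ if $\liminf_ns_2\ell/\sqrt n>0$.
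\end{corollary}

\begin{remark}[The Price of Robustness]
Unlike the estimator of \citet{npi}, $\hat\mu$ is not protected against a misspecified outcome model. This cannot be avoided, because an estimator that is regular for unrestricted outcome regressions has variance at least $V$ \citep{hahn}. Our results show that this protection costs exactly $V-V_*$ below the threshold, and nothing at or above it.
\end{remark}

\begin{remark}[An Incorrect Working Variance]
If $\omega$ is not proportional to $\sigma^2$, then $\E\varphi_\tau^2$ may exceed $V$. When Assumption \ref{a5} holds with $s_1\ell=o(\sqrt n)$, one can use $a\hat\mu+(1-a)\hat\mu^\dagger$, with $a\in[0,1]$ minimizing the sample variance of the same combination of the estimated influence functions. Along a subsequence, either $\E(\varphi_\tau-\varphi)^2\to0$ and the choice of $a$ is immaterial, or the optimal $a$ is estimated consistently. The resulting variance is asymptotically at most $\min(\E\varphi_\tau^2,V)$.
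\end{remark}

\subsection{Comparison with the Related Work}\label{sec:compare}

For fixed $d$, the bound of the linear model is $V(0)$, by the theory of conditional moment restrictions \citep{chamberlain}. That a correct linear model can improve on $V$ is thus classical. The question in high dimensions is how much of this improvement survives, and how much more sparsity adds.

The closest method is approximate residual balancing \citep{aiw}, which balances all covariates to within order $\sqrt{\ell/n}$. Its bias is bounded by the imbalance times the $\ell_1$ error of the Lasso. Even with $s_2$ known, this argument requires a tolerance $o\{1/(s_2\sqrt\ell)\}$. Section~\ref{sec:example} gives a design in which every such tolerance is inefficient.

The closest theory is that of \citet{vdg}. For one coefficient in a Gaussian regression, she shows that the debiased Lasso can have a smaller variance than the corresponding diagonal entry of the precision matrix, and she proves efficiency in special cases. Theorem~\ref{thm:low} gives matching bounds for our functional at every interior sequence.

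Above the threshold, $V$ is attained by \citet{bwz} for $s_2=O(n^{3/4}/\log d)$ and by \citet{ws} for $s_2=o\{n/(\log n\log d)\}$. Theorem~\ref{thm:high} shows that this variance is optimal within the sparse model, which does not follow from the bound of \citet{hahn}.

The proofs adapt several known devices. Replacing a vector by a random sparse one is Maurey's argument \citep{pisier}. The role of $s_2^2$ coordinates in estimating a sparse sum is known from \citet{cct}. Hiding a sparse coefficient vector together with a sparse perturbation of the design is due to \citet{ren} and \citet{cg}, and perturbing two nuisance functions jointly appears in \citet{robins}. Those lower bounds concern rates. Here the mixtures are compared with a Gaussian shift, which gives the constants.

\section{An Illustration}\label{sec:example}

Let $U_1,U_2,R_4,\dots,R_d$ be independent random signs and let $m\to\infty$. The covariates are $1$, $U_1$, $U_2$, the $m$ variables $R_j+U_1U_2/\sqrt m$ for $4\le j\le m+3$, and the remaining $R_j$. Take $\alpha=0$, $\sigma^2=1$ and $\pi=\expit\{b_0(U_1+U_2)\}$. With $\vartheta=\tanh b_0\in(0,1)$, this means $\pi=1/2+\vartheta(U_1+U_2)/4$. Assume $d\ge n^{1+c}$, $\ell=o(\sqrt n)$ and $s_2\to\infty$. The assumptions hold for a large enough $C_0$.

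By symmetry, $w_0$ is a linear combination of $1$, $U_1+U_2$ and $U_1U_2+m^{-1/2}\sum_{j=4}^{m+3}R_j$. These functions have means $(1,0,0)$, and their Gram matrix weighted by $\pi$ is
\[
\begin{pmatrix}1/2&\vartheta/2&0\\ \vartheta/2&1&\vartheta/2\\0&\vartheta/2&1\end{pmatrix}.
\]
Inverting it gives $V(0)=2(4-\vartheta^2)/(4-3\vartheta^2)$ and $\|\theta_0\|_1\asymp\sqrt m$. By \eqref{eq:gap}, $V_*=V(0)$ when $s_2\gtrsim\sqrt m$.

Using only the first two functions gives the variance $4/(2-\vartheta^2)$ and an imbalance of order $m^{-1/2}$. These weights are feasible at tolerance $1/(Ms_2)$ when $s_2=o(\sqrt m)$. They are then asymptotically optimal by \eqref{eq:dual}, because their coefficient vector has bounded $\ell_1$ norm. Table~\ref{tab} collects the results.

\begin{table}[h]
\centering
\caption{The efficiency bound in the example. In the first two rows, $s_2\ell=o(\sqrt n)$.}\label{tab}
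\medskip
\begin{tabular}{llcc}
\toprule
Sparsity & Bound & $\vartheta=0.9$ & $\vartheta\to1$\\
\midrule
$s_2=o(\sqrt m)$ & $4/(2-\vartheta^2)$ & 3.36 & 4\\
$s_2\gtrsim\sqrt m$ & $2(4-\vartheta^2)/(4-3\vartheta^2)$ & 4.06 & 6\\
$s_2\gtrsim\sqrt n/\ell$ & $V=(2-\vartheta^2)/(1-\vartheta^2)$ & 6.26 & $\infty$\\
\bottomrule
\end{tabular}
\end{table}

The example has three consequences. First, the ratio $V/V_*$ is unbounded. Second, suppose that $s_2^2\ll m\lesssim s_2^2\ell$. Weights with a common tolerance $o\{1/(s_2\sqrt\ell)\}$ then have variance at least that of the second row, by the sample version of the inequality that proves \eqref{eq:dual}. The proposed estimator attains the first row. Third, suppose that $\sqrt m\lesssim s_2=o(m)$. A submodel with a fixed support of size $s_2$ has Cram\'er--Rao bound at most $4/(2-\vartheta^2)+O(s_2/m)$, which is strictly below the true bound.

\section{Discussion}

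Several questions remain open. We have not found the exact minimax risk of irregular estimators at the critical scales, namely when $s_2\asymp\sqrt n/\ell$ or when $V(\tau)$ changes at $\tau\asymp1/s_2$. For $d\le n^{1+o(1)}$, Theorem~\ref{thm:low} still applies, but we do not locate the point at which the bound reaches $V$. Our formula uses the bounded spectrum in Assumption \ref{a3}, and we do not know its analogue under sparse eigenvalue conditions alone. Finally, efficiency is local in the variance function, and the weights $\hat w$ may be negative, so $\hat\mu$ lacks the sample boundedness of the estimator of \citet{npi}.

\appendix
\section{Supplementary Material: Proofs}

\subsection{Preliminaries}

We use two standard facts for subsamples $I$ with $|I|\asymp n$, when $\ell=o(n)$ and $A$ is large.

\begin{itemize}
\item[(F1)] If $\|G\|_{\psi_2}\le C$, then $\|(\PP_I-\E)GX\|_\infty\le\lambda/2$ with probability at least $1-2(d\vee n)^{-2}$. This follows from Bernstein's inequality and a union bound. It holds conditionally when $G$ depends on an independent subsample.
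\item[(F2)] If $s_2\ell=o(n)$, then $\|\hat\alpha-\alpha\|_1=O_p(s_2\lambda)$ and $\|\hat\alpha-\alpha\|_2=O_p(s_2^{1/2}\lambda)$ \citep{brt,rz}. Under Assumption \ref{a5} with $s_1\ell=o(\sqrt n)$, the logistic Lasso $\hat\beta$ with penalty $\lambda$ satisfies the same bounds with $s_1$ in place of $s_2$ \citep{negahban}.
\end{itemize}

\begin{lemma}\label{lem:pop}
Let $\tau\le1/2$, $\theta=\theta_\tau$, $\zeta=\xi-J\theta$ and $\nu=\theta^\top J\theta$. Then
\[
\|\zeta\|_\infty\le\tau,\qquad \xi^\top\theta=\nu+\tau\|\theta\|_1,\qquad \|\theta\|_2+\|\zeta\|_2+\tau\|\theta\|_1\le C,\qquad \nu\ge c .
\]
The function $w_\tau$ minimizes $\E(\pi\omega w^2)$ under the constraint in \eqref{eq:Vtau}, and the minimum is
\begin{equation}\label{eq:dual}
\nu=\max_{x\in\RR^d}\{2\xi^\top x-x^\top Jx-2\tau\|x\|_1\}.
\end{equation}
If $\omega=\sigma^2$, then \eqref{eq:gap} holds.
\end{lemma}

\begin{proof}
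The first two statements are the optimality conditions of \eqref{eq:theta}. The eigenvalues of $J$ lie in $[c,C]$ and $\|\xi\|_2\le C$, which gives the third. Since $\E\{(\pi w_\tau-1)X\}=-\zeta$, the function $w_\tau$ is feasible. The constraint for the intercept gives $\E(\pi w_\tau)\ge1/2$, so $\nu=\E(\pi\omega w_\tau^2)\ge c$.

For any feasible $w$ and any $x$, expanding $\E\{\pi\omega(w-x^\top X/\omega)^2\}\ge0$ gives
\[
\E(\pi\omega w^2)\ge2x^\top\E(\pi wX)-x^\top Jx\ge2\xi^\top x-x^\top Jx-2\tau\|x\|_1 .
\]
Equality holds at $(w,x)=(w_\tau,\theta)$. This proves optimality and \eqref{eq:dual}. Taking $x=\theta_0$ gives the second part of \eqref{eq:gap}. The first part follows from $\E\{\pi\sigma^2w_0(1/\pi-w_0)\}=\theta_0^\top(\xi-J\theta_0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

Let $S$ be the support of $\alpha$, and let $\theta,\zeta,\nu$ be as in Lemma~\ref{lem:pop}.

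\emph{Screening.} Put $\Theta=\{\E(TXX^\top)\}^{-1}$. By (F1), Bernstein's inequality and a union bound over $j$, with probability tending to one the vectors $\gamma_i=X_i^\top\Theta e_j$ are feasible in Step 2 and have objective value at most $C$, for all $j$. This event $\mathcal E$ depends only on $(X_i,T_i)_{i\in I'}$. We have
\[
\check\alpha_j-\alpha_j=N_j+(e_j-\PP_{I'}T\gamma^{(j)}X)^\top(\hat\alpha-\alpha),\qquad N_j=\PP_{I'}T\gamma^{(j)}\epsilon .
\]
Conditioning on the covariates and treatments gives $\E(N_j^21_{\mathcal E})\le C/n$. On $\mathcal E$, the second term is at most $\lambda\|\hat\alpha-\alpha\|_1=o_p(n^{-1/2})$, uniformly in $j$. Hence, with probability tending to one, $\sqrt n|\check\alpha_j-\alpha_j|\le1+\sqrt n|N_j|$ for all $j$. Markov's inequality now gives
\begin{align}
\|\alpha_{\hat S^c}\|_1&\le n^{-1/2}\sum_{j\in S}(t+1+\sqrt n|N_j|)=O_p(s_2t/\sqrt n),\label{eq:miss}\\
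\|\zeta_{\hat S}\|_2^2&\le s_2\tau^2+t^{-2}\sum_{j\notin S}\zeta_j^2(1+\sqrt n|N_j|)^2=o_p(1).\label{eq:share}
\end{align}

\emph{Convergence of the weights.} Define
\[
\theta'=\theta+J^{-1}\{\zeta_{\hat S}+(\lambda/\tau)\zeta_{\hat S^c}\},\qquad w'=\theta'^\top X/\omega .
\]
The vector $\theta'$ depends only on $I'$ and has bounded norm. By \eqref{eq:share} and \eqref{eq:tuning}, $\|\theta'-\theta\|_2=o_p(1)$. The population imbalance of $w'$ is $J\theta'-\xi=-(1-\lambda/\tau)\zeta_{\hat S^c}$. It vanishes on $\hat S$ and is at most $\tau-\lambda$ in absolute value elsewhere. By (F1), $w'$ is feasible in Step 3 with probability tending to one. Therefore
\[
\PP_IT\hat\omega\hat w^2\le\PP_IT\hat\omega w'^2=\nu+o_p(1).
\]
The constraints of Step 3 and Lemma~\ref{lem:pop} give
\[
\PP_IT\omega\hat ww_\tau=\theta^\top\PP_IT\hat wX\ge\theta^\top\PP_IX-\tau\|\theta\|_1=\nu+o_p(1).
\]
Since $\PP_I(\hat\omega-\omega)^2w_\tau^2=o_p(1)$, the Cauchy--Schwarz inequality allows us to replace $\omega$ by $\hat\omega$ on the left. Also $\PP_IT\hat\omega w_\tau^2=\nu+o_p(1)$. Expanding $\PP_IT\hat\omega(\hat w-w_\tau)^2$, we obtain
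\begin{equation}\label{eq:wconv}
\PP_IT(\hat w-w_\tau)^2=o_p(1).
\end{equation}

\emph{The expansion.} Direct calculation gives
\[
\hat\mu_I-\mu-\PP_I\varphi_\tau=\PP_IT(\hat w-w_\tau)\epsilon+\{\PP_I(1-T\hat w)X\}^\top(\tilde\alpha-\alpha).
\]
Given the data in $I'$ and $(X_i,T_i)_{i\in I}$, the first term is centered, and its variance is $o_p(1/n)$ by \eqref{eq:wconv}. By (F2) and \eqref{eq:miss}, the second term is bounded in absolute value by
\[
\lambda\|\hat\alpha-\alpha\|_1+\tau\|\alpha_{\hat S^c}\|_1=O_p(s_2\ell/n+s_2\tau t/\sqrt n)=o_p(n^{-1/2}).
\]
Averaging over the two halves proves the expansion. The function $\varphi_\tau$ has bounded fourth moment, and its variance $\E g^2+\E(\pi\sigma^2w_\tau^2)$ is at least $c$. Lyapunov's theorem gives asymptotic normality.

\emph{Variance estimation.} We have $\max_i|X_i^\top(\hat\alpha-\alpha)|=O_p(\sqrt\ell\,s_2\lambda)=o_p(1)$ and $\PP_IT\hat w^2=O_p(1)$. By \eqref{eq:wconv} and the conditional Markov inequality, $\PP_IT(\hat w-w_\tau)^2\epsilon^2=o_p(1)$. The estimated influence function therefore differs from $\varphi_\tau$ by $o_p(1)$ in empirical $L_2$ norm, and $\hat V$ is consistent. The last claim of the theorem follows from Lemma~\ref{lem:pop}. \qed

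\subsection{Proof of Theorem \ref{thm:low}(2)}\label{sec:reg}

For $M_n\to\infty$ slowly enough, $V\{1/(M_ns_2)\}\to V_*$ and $M_ns_2\lambda\to0$. Since $s_2\tau t=M_n^{-1/2}$, condition \eqref{eq:tuning} holds. Theorem~\ref{thm:upper} thus applies under every sequence $Q_n\in\M$. It remains to show that the variance of $\varphi_\tau$ under $Q_n$ tends to $V_*$ when $\|Q_n-P_n\|_{TV}\to0$.

If $G$ has bounded second moments under both laws, then $|\E_{Q_n}G-\E_{P_n}G|\le C\|Q_n-P_n\|_{TV}^{1/2}$. Apply this to $v^\top X$, $T(v^\top X)^2/\omega$, $T(v^\top X)^2$ and $TYv^\top X$ for unit vectors $v$. It follows that $\xi$, $J$ and $\alpha=\Theta\,\E(TXY)$ differ by $o(1)$ between the two laws, in Euclidean or operator norm. By the strong convexity of \eqref{eq:theta}, so does $\theta_\tau$. The two influence functions therefore differ by $o(1)$ in $L_2(Q_n)$. Applying the same inequality to the square of the influence function at $P_n$ completes the proof. \qed

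\subsection{A Reduction for the Lower Bounds}

Write $P=P_n$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and norm of $L_2(P)$. Expectations over a prior are denoted by $\E_\Pi$. Define
\[
\bar\epsilon=\epsilon1\{|\epsilon|\le\log n\}-\E[\epsilon1\{|\epsilon|\le\log n\}\mid X],\qquad b=\bar\epsilon/\E(\bar\epsilon\epsilon\mid X).
\]
By Assumption \ref{a4}, for large $n$ and uniformly in $X$,
\[
\E(b\mid X)=0,\quad \E(b\epsilon\mid X)=1,\quad \E(b^2\mid X)=\sigma^{-2}+o(1),\quad \E(b^4\mid X)\le C,\quad |b|\le C\log n .
\]
Call a pair $(F,u)$ \emph{admissible} if $F$ is a centered function of $X$, $\|u\|_0\le s_2/2$, and $\|F\|_{\psi_2}+\|u\|_2\le Cn^{-1/4}$. For such a pair, define the centered function $f$ by
\[
1+f=(1+F)(1+Tb\,u^\top X).
\]

\begin{lemma}\label{lem:alt}
For large $n$, each admissible pair defines a law $Q\in\M$ with the same propensity score as $P$. Uniformly over admissible pairs, $\|Q-P\|_{TV}=O(n^{-1/4})$ and
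\[
\E\Big|\frac{dQ^n}{dP^n}-\prod_{i=1}^n\{1+f(O_i)\}\Big|=o(1),\qquad \mu(Q)-\mu(P)=\langle f,\varphi\rangle+o(1/n).
\]
\end{lemma}

\begin{proof}
Let $B=\{|F|+|u^\top X|\le n^{-1/8}\}$, so that $P(B^c)\le C\exp(-cn^{1/4})$. Under $Q$, let $X$ have density proportional to $(1+F)1_B$ with respect to $P$. Multiply the conditional density of $Y(1)$ by $1+b\,u^\top X$, and leave the assignment of treatment and the law of the control outcome given $X$ unchanged.

On $B$, both density ratios are $1+o(1)$ uniformly, and the regression is exactly $(\alpha+u)^\top X$. Since $P$ is interior, it follows that $Q\in\M$.

The density of the observed data is $(1+f)1_B/\E\{(1+f)1_B\}$. It differs from $1+f$ by $o(n^{-2})$ in $L_1(P)$, so the $n$-fold products differ by at most $\{1+o(n^{-2})\}^n-1=o(1)$. The bound on the total variation follows from $\|f\|=O(n^{-1/4})$. Finally,
\[
\mu(Q)-\mu(P)=\E(Fg)+\E\{(1+F)u^\top X\}+o(1/n),
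\]
and the first two terms on the right add up to $\langle f,\varphi\rangle$.
\end{proof}

Consider a prior on admissible pairs under which $f=\A z$. Here $z$ is a bounded random element of a Hilbert space, and $\A$ is a nonrandom linear map into the centered functions of $L_2(P)$ with $\|\A\|^2\le C_1$. Let $z'$ be an independent copy of $z$, put $\bar z=\E_\Pi z$ and $\bar f=\E_\Pi f$, and define
\[
L=\E_\Pi\prod_i\{1+f(O_i)\},\qquad \bar L=\prod_i\{1+\bar f(O_i)\},\qquad
D_n^2=\E_\Pi e^{C_1n\langle z,z'\rangle}-e^{C_1n\|\bar z\|^2}.
\]

\begin{lemma}\label{lem:tensor}
We have $\E(L-\bar L)^2\le D_n^2$ and $n\Var_\Pi\langle f,\varphi\rangle\le2D_n\|\varphi\|^2$.
\end{lemma}

\begin{proof}
Expand the products over subsets of $\{1,\dots,n\}$. Terms belonging to different subsets are orthogonal, so
\[
\E(L-\bar L)^2=\sum_{r=1}^n\binom nr\|\E_\Pi f^{\otimes r}-\bar f^{\otimes r}\|^2
\le\sum_{r\ge0}\frac{(C_1n)^r}{r!}\|\E_\Pi z^{\otimes r}-\bar z^{\otimes r}\|^2 .
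\]
The last sum equals $\E_\Pi e^{C_1n\langle z,z'\rangle}-2\E_\Pi e^{C_1n\langle z,\bar z\rangle}+e^{C_1n\|\bar z\|^2}$, which is at most $D_n^2$ by Jensen's inequality. The term with $r=2$ is $\binom n2$ times the squared Hilbert--Schmidt norm of the covariance operator of $f$. Since $\binom n2\ge n^2/4$, the second claim follows.
\end{proof}

Now let $\chi=\chi_n$ be a centered function with bounded fourth moment, such that $\|\chi\|^2\to\mathcal I>0$ and $\langle\chi,\varphi\rangle\to\dot\mu$. For a fixed real $h$, a sequence of priors as above is an \emph{$h$-prior} if $\|\sqrt n\bar f-h\chi\|\to0$. Its \emph{defect} is $\limsup_nD_n$. The constant in the definition of admissibility may depend on $h$.

\begin{lemma}\label{lem:reduce}
(a) If there are $h$-priors with defect $O(h^2)$ as $h\downarrow0$, then the limit of every regular estimator has variance at least $\dot\mu^2/\mathcal I$.

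(b) If there are $h$-priors with defect zero for every $h\neq0$, then the local minimax variance is at least $\dot\mu^2/\mathcal I$.
\end{lemma}

\begin{proof}
Put $\Delta=\sqrt n\{\mu(Q)-\mu(P)\}$ and $Z_n=\sqrt n\{\bar\mu-\mu(P)\}$. By Lemmas \ref{lem:alt} and \ref{lem:tensor}, $\E_\Pi\Delta\to h\dot\mu$, and $\limsup_n\Var_\Pi\Delta$ is at most a constant times the defect.

(a) Let $H$ be a bounded function with two bounded derivatives. Regularity along every sequence implies that $\E_QH(Z_n)=\E H(Z+\Delta)+o(1)$ uniformly over the support of the prior. By Taylor's theorem,
\[
\E_\Pi\E_QH(Z_n)-\E_PH(Z_n)=h\dot\mu\,\E H'(Z)+O(h^2)+o(1).
\]
By Lemma~\ref{lem:alt}, the left side equals $\Cov_P\{L,H(Z_n)\}+o(1)$. Moreover, $\Var_P\bar L=(1+\|\bar f\|^2)^n-1\to e^{h^2\mathcal I}-1$. Lemma~\ref{lem:tensor} and the Cauchy--Schwarz inequality give
\[
|h\dot\mu\,\E H'(Z)|\le\{(e^{h^2\mathcal I}-1)^{1/2}+O(h^2)\}\{\Var H(Z)\}^{1/2}+O(h^2).
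\]
Dividing by $h$ and letting $h\downarrow0$, we get $\dot\mu^2\{\E H'(Z)\}^2\le\mathcal I\Var H(Z)$. If $\E Z^2=\infty$, there is nothing to prove. Otherwise let $H$ tend to the identity, with $|H(x)|\le|x|$, $0\le H'\le1$ and $H'\to1$ pointwise.

(b) Since $\sqrt n\bar f$ is uniformly square integrable,
\[
\log\bar L=hn^{-1/2}\sum_i\chi(O_i)-h^2\mathcal I/2+o_p(1).
\]
By Lemmas \ref{lem:alt} and \ref{lem:tensor}, the likelihood ratio of the mixture $\E_\Pi Q^n$ has the same expansion. These mixtures, indexed by $h$ and with $P^n$ at $h=0$, are therefore locally asymptotically normal with information $\mathcal I$.

We have $\Delta\to h\dot\mu$ in prior probability, and $\Lambda$ is bounded and uniformly continuous. Hence, for each $h$, the maximal risk over the neighborhood is at least $\E_\Pi\E_Q\Lambda(Z_n-h\dot\mu)-o(1)$. The H\'ajek--Le Cam theorem \citep[Section 3.11]{vdvw} states that, in such a family, the supremum over finite sets of $h$ of the limit inferior of the maximal risk for estimating $h\dot\mu$ is at least $\E\Lambda\{N(0,\dot\mu^2/\mathcal I)\}$.
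\end{proof}

In the next two proofs we pass to subsequences, without further comment, so that $\mathcal I$ and $\dot\mu$ exist.

\subsection{Proof of Theorem \ref{thm:low}(1) and (3)}

Take $\omega=\sigma^2$, a tolerance $\tau\le1/2$ with $s_2\tau$ bounded away from zero, and $\theta=\theta_\tau$. Let $\chi=g+Tb\,\theta^\top X$. By Lemma~\ref{lem:pop},
\[
\|\chi\|^2=V(\tau)+o(1),\qquad \langle\chi,\varphi\rangle=\E g^2+\xi^\top\theta\ge V(\tau).
\]
Thus $\dot\mu^2/\mathcal I\ge\lim_nV(\tau)$.

Fix $h\ne0$ and put $a=16|h|\|\theta\|_1/s_2\le C|h|/(s_2\tau)$. We construct a random vector $U$ with mean $h\theta$. If $|h\theta_j|>a/2$, set $U_j=h\theta_j$. There are at most $s_2/8$ such indices. For each other index, let $p_j=|h\theta_j|/a\le1/2$. Group these indices greedily into blocks whose total $p_j$ is at most one and, except in the last block, exceeds $1/2$. Since $\sum_jp_j\le s_2/16$, there are at most $s_2/8+1$ blocks. Independently in each block, select at most one index, choosing $j$ with probability $p_j$. Set $U_j=a\sign(h\theta_j)$ for the selected indices and $U_j=0$ for the others.

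Then $\E_\Pi U=h\theta$, $\|U\|_0\le s_2/4+1\le s_2/2$, and $\|U\|_2^2\le Ch^2+a^2s_2=O(\sqrt n)$. The pair $F=hg/\sqrt n$, $u=U/\sqrt n$ is therefore admissible. We have $f=\A z$ with
\[
z=n^{-1/2}(h,U),\qquad \A(x,y)=xg+(1+hg/\sqrt n)Tb\,y^\top X .
\]
For $n\ge h^2$, the bound $C_1$ on $\|\A\|^2$ does not depend on $h$. Also $\|\sqrt n\bar f-h\chi\|=O(n^{-1/2})$, so this is an $h$-prior.

Let $U'$ be an independent copy of $U$. Each block contributes to $\E_\Pi\exp(C_1U^\top U')$ the factor
\[
1+\sum_jp_j^2(e^{C_1a^2}-1)\le\exp\Big(C_1h^2e^{C_1a^2}\sum_j\theta_j^2\Big),
\]
where the sums run over the block and we used $e^x-1\le xe^x$. Consequently,
\[
D_n^2\le e^{C_1h^2}\Big\{\exp\big(C_1h^2\|\theta\|_2^2e^{C_1a^2}\big)-\exp\big(C_1h^2\|\theta\|_2^2\big)\Big\}.
\]

If $\tau=1/(Ms_2)$ with $M$ fixed, then $a\le CM|h|$ and the defect is $O(h^2)$. Lemma~\ref{lem:reduce}(a) gives $\Var(Z)\ge\lim_nV\{1/(Ms_2)\}$, and letting $M\to\infty$ proves (1). If $s_2\tau\to\infty$, then $a\to0$ and the defect is zero for every $h$. Lemma~\ref{lem:reduce}(b) proves (3). \qed

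\subsection{Proof of Theorem \ref{thm:high}}

Fix $\delta>0$. Constants in this proof may depend on $\delta$. Define
\[
q(X)=\|X\|_2^2/d,\qquad \eta(X)=\frac{\sigma^2(X)}{\pi(X)\{q(X)\vee\delta\}},\qquad \chi=g+Tb\,\eta q .
\]
The function $\eta$ is bounded, and $\eta q=(\sigma^2/\pi)\min(1,q/\delta)$. Both $\|\chi\|^2$ and $\langle\chi,\varphi\rangle$ differ from $V$ by at most $C'P(q<\delta)+o(1)$, where $C'$ does not depend on $\delta$. By \eqref{eq:nondeg}, $\dot\mu^2/\mathcal I\to\lim_nV$ as $\delta\downarrow0$. By Lemma~\ref{lem:reduce}, it suffices to construct $h$-priors with defect zero, for all small $h>0$ in part (1) and for all $h\neq0$ in part (2).

\emph{The prior.} Let $\kappa=\E(\eta X)$ and $\tilde X=\eta X-\kappa$, and note that $\|\kappa\|_2\le C$. Put $\rho=|h|^{1/2}n^{-1/4}$. For a unit vector $v$, set
\[
F=hg/\sqrt n+\rho\,v^\top\tilde X,\qquad u=\sign(h)\rho v .
\]
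Multiplying out gives $f=\rho\,v^\top W+h\chi_v/\sqrt n$, where
\[
W=\tilde X+\sign(h)(1+hg/\sqrt n)TbX,\qquad \chi_v=g+Tb\,(v^\top\tilde X)(v^\top X).
\]
Thus $f=\A z$, where $z=(\rho v,h\chi_v/\sqrt n)$ lies in the direct sum of $\RR^d$ and the centered functions of $L_2(P)$, and $\A(x,y)=x^\top W+y$. For $n\ge h^2$, we have $\|\A\|^2\le C_1$ with $C_1$ independent of $h$. Also $\|\chi_v\|\le C$ for all unit $v$.

Let
\[
k=\big\lceil2C_1|h|\sqrt n/\log(d/n)\big\rceil .
\]
Then $k\to\infty$ and $k^2=O(n)$. For large $n$, we have $k\le s_2/2$ if $|h|$ is small in part (1), and for every $h$ in part (2). Choose $k$ disjoint blocks of $p=\lfloor d/k\rfloor$ coordinates, and let $\mathcal J$ be their union. Independently in each block, pick one coordinate uniformly and give it the value $\pm k^{-1/2}$ with a uniform random sign. This defines a random $k$-sparse unit vector $v$ with $\E_\Pi v=0$, and the pair $(F,u)$ is admissible.

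\emph{The quadratic part.} Let $\chi_v^0=g+Tb\,\eta\,(v^\top X)^2$. Then
\[
\E_\Pi\|\chi_v-\chi_v^0\|^2\le C\E_\Pi(\kappa^\top v)^2\le C/d .
\]
Moreover, $\E_\Pi(v^\top X)^2=\|X_{\mathcal J}\|_2^2/(kp)$, which differs from $q$ by $O(k/d)$ in $L_2(P)$. Hence $\|\E_\Pi\chi_v-\chi\|\to0$, and we have an $h$-prior.

For $x,x'\in\RR^d$, the independence and symmetry of the blocks give
\[
\Cov_\Pi\{(v^\top x)^2,(v^\top x')^2\}=2\Big(\frac{x_{\mathcal J}^\top x'_{\mathcal J}}{kp}\Big)^2+\frac1{k^2}\sum_{l=1}^kR_l(x,x'),
\]
where $|R_l|$ is at most a constant times the average of $x_j^4+x_j'^4$ over block $l$. Let $X'$ be an independent copy of $X$. Assumption \ref{a3} gives $\E(X_{\mathcal J}^\top X'_{\mathcal J})^4\le C\E\|X\|_2^4\le Cd^2$. The covariance above, evaluated at $(X,X')$, therefore has $L_2$ norm $O(1/d+1/k)$.

It follows that the covariance operator $\Gamma$ of $\chi_v^0$ tends to zero in Hilbert--Schmidt norm. For an independent copy $v'$ of $v$,
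\[
\Var_\Pi\langle\chi_v^0,\chi_{v'}^0\rangle=\|\Gamma\|_{HS}^2+2\langle\E_\Pi\chi_v^0,\Gamma\,\E_\Pi\chi_v^0\rangle\to0 .
\]
Thus the bounded variable $\langle\chi_v,\chi_{v'}\rangle$ converges to $\mathcal I$ in probability.

\emph{The linear part.} Let $N$ be the number of blocks in which $v$ and $v'$ pick the same coordinate. It is binomial with parameters $k$ and $1/p$, and $|v^\top v'|\le N/k$. By the choice of $k$,
\[
\E_\Pi\exp\big(C_1|h|\sqrt n\,|v^\top v'|\big)\le\exp\Big(\frac kp\,e^{C_1|h|\sqrt n/k}\Big)\le\exp\Big(C\,\frac nd\sqrt{\frac dn}\Big)\to1 .
\]
Hence $\exp(C_1|h|\sqrt n\,v^\top v')\to1$ in $L_1$ of the prior.

Finally, $n\langle z,z'\rangle=|h|\sqrt n\,v^\top v'+h^2\langle\chi_v,\chi_{v'}\rangle$ and $n\|\bar z\|^2\to h^2\mathcal I$. Both terms in the definition of $D_n^2$ therefore converge to $\exp(C_1h^2\mathcal I)$, and the defect is zero. \qed

\subsection{Proof of Proposition \ref{prop:V}}\label{sec:proofV}

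Split the sample into thirds $I,I',I''$. On $I'$, compute the Lasso estimators $\hat\alpha$ and $\hat\beta$, and put $\hat\pi(x)=\expit(\hat\beta^\top x)\vee(2C_0)^{-1}$. Let $\hat r\in\RR^I$ minimize $\PP_Ir^2$ subject to
\[
\big\|\PP_I(1-\hat\pi)rX-\PP_{I''}T\hat\pi^{-1}(1-\hat\pi)(Y-\hat\alpha^\top X)X\big\|_\infty\le\lambda ,
\]
with $\hat r=0$ if there is no feasible point. Define
\[
\hat\mu^\dagger_I=\PP_I\{\hat\alpha^\top X+\hat r+T\hat\pi^{-1}(Y-\hat\alpha^\top X-\hat r)\},
\]
and let $\hat\mu^\dagger$ be the average over the three cyclic rotations of the thirds, weighted by their sizes.

Put $G=(\alpha-\hat\alpha)^\top X$ and $r^*=(\pi/\hat\pi)G$. At $r=r^*$, the two averages in the constraint have the same mean given $I'$. By (F1) and (F2), $r^*$ is feasible with probability tending to one. On that event,
\[
\PP_I\hat r^2\le\PP_Ir^{*2}=o_p(1),\qquad \|\PP_I(1-\hat\pi)(r^*-\hat r)X\|_\infty\le2\lambda .
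\]
Direct calculation gives
\[
\hat\mu_I^\dagger-\mu-\PP_I\varphi=\PP_IT\epsilon(\hat\pi^{-1}-\pi^{-1})+\PP_I(T/\hat\pi-1)(G-\hat r).
\]
The first term is $o_p(n^{-1/2})$ by conditioning on $I'$. Given $I'$, $I''$ and $(X_i)_{i\in I}$, the second term has variance $o_p(1/n)$ and mean
\begin{equation}\label{eq:bias}
-\PP_I(\pi/\hat\pi-1)^2G+\PP_I(\pi/\hat\pi-1)(r^*-\hat r).
\end{equation}

Let $y=(\beta-\hat\beta)^\top X$. Then $|\pi/\hat\pi-1|\le C|y|$ and $|\pi/\hat\pi-1-(1-\hat\pi)y|\le Cy^2$. For $|y|\le c$ these bounds follow from Taylor's theorem, and otherwise from the boundedness of $\pi/\hat\pi$. Hence \eqref{eq:bias} is at most
\[
2\lambda\|\hat\beta-\beta\|_1+C(\PP_Iy^4)^{1/2}\big[(\PP_IG^2)^{1/2}+\{\PP_I(r^*-\hat r)^2\}^{1/2}\big]=O_p(s_1\ell/n)
\]
in absolute value. This is $o_p(n^{-1/2})$, which proves the expansion.

Regularity follows as in Section~\ref{sec:reg}, once we check that the propensity scores of $Q_n$ and $P_n$ are close. The bounded function $(T-\pi_{P_n})(\pi_{Q_n}-\pi_{P_n})$ has mean zero under $P_n$ and mean $\E_{Q_n}(\pi_{Q_n}-\pi_{P_n})^2$ under $Q_n$. The latter therefore tends to zero. Since $\|\beta\|_2\le C$ by Assumptions \ref{a2} and \ref{a3}, $1/\pi_{P_n}$ has bounded moments of all orders under $Q_n$, and $V(Q_n)-V(P_n)\to0$. \qed

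\end{document}
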